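\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Mat}{\operatorname{M}}
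\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[The number of squares on compact real surfaces]{The number of squares in factorizations of non-negative matrix polynomials on compact real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A positive semidefinite $n\times n$ matrix polynomial on a nonsingular compact affine real surface is shown to factor as $B^*B$, where $B$ has $\max\{n+2,33\}$ rows, whatever the surface and the degree. An explicit example needs $n+2$ rows for each $n\ge2$, so the bound is optimal for $n\ge31$. On the torus the optimal number is $n+1$ for every $n$. In particular, every non-negative trigonometric polynomial in two variables is a sum of two hermitian squares.
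\end{abstract}

\maketitle

\section{Introduction}

Theorem~\ref{thm:main} below is a quantitative form of the factorization theorem of Dritschel, Klep, McCullough and Vol\v ci\v c \cite[Theorem 3.1]{DKMV}. Their theorem says that an $n\times n$ matrix polynomial $A$ that is positive semidefinite on a nonsingular compact affine real surface equals $B^*B$ for an $m\times n$ matrix polynomial $B$. It puts no bound on $m$, the number of squares. We prove that $m=\max\{n+2,33\}$ always works, and that $n+2$ cannot be lowered to $n+1$ for any $n\ge2$. For bivariate Fej\'er--Riesz factorization we find the optimal $m$ for every $n$.

\begin{theorem}\label{thm:torus}
Let $A(z,w)$ be an $n\times n$ matrix-valued Laurent polynomial with $A\succeq0$ on the torus $\T^2$. Then there is an $(n+1)\times n$ analytic matrix polynomial $B(z,w)$ with $A=B^*B$ on $\T^2$. If $\det A\not\equiv0$, then $B$ can be chosen square if and only if $\det A=|p|^2$ on $\T^2$ for some polynomial $p$.
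\end{theorem}

Three corollaries follow. Corollary~\ref{c:pyth} bounds the Pythagoras numbers of nonsingular compact surfaces by $66$ and shows that the torus has Pythagoras number $4$. Corollary~\ref{c:para} completes bivariate Laurent isometries to unitary matrices. Corollary~\ref{c:bell} shows that five squares suffice in the Bell scenario algebra of \cite[Corollary 4.2]{DKMV}.

Earlier results on the torus \cite{Dri,GL} and on compact surfaces \cite{Sch06,DKMV} give no bound on the number of squares that is independent of the polynomial. Such a bound cannot come from a degree bound, since there is none; see \cite[Section 1]{DKMV}. The closest sharp result is one-dimensional: over $\R[t]$, Hanselka and Sinn \cite{HS} obtain real factorizations with $n+1$ rows. Pythagoras numbers are finite for affine curves and infinite for $\R[x,y]$ \cite{CDLR}, for many other noncompact surfaces \cite{BGK}, and in real dimension at least three \cite{FRS}. Finiteness is known once denominators without real zeros are allowed on the plane \cite{Kow}. We know of no earlier affine surface with Zariski dense real points whose coordinate ring was shown to have finite Pythagoras number.

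One question is left open. For $n\le30$ we do not determine the best bound valid on all surfaces. It is at most $33$, and it is at least $n+2$ when $n\ge2$.

Section~\ref{s:examples} gives the lower bounds, Section~\ref{s:main} proves the two theorems, and Section~\ref{s:cors} derives the corollaries.

\subsection*{Notation}
Throughout, $X$ is a nonsingular irreducible affine surface over $\R$ with $X(\R)$ nonempty and compact. Put $R=\R[X]$ and $S=\C\otimes_\R R$, with fraction fields $K$ and $E$. Elements of $S$ are functions on $X(\C)$, with the involution $\bar s(\zeta)=\overline{s(\bar\zeta)}$. We write $|s|^2=s\bar s\in R$, and $V(\fa)\subseteq X(\C)$ for the zero set of an ideal $\fa$. Both $R$ and $S$ are regular domains of dimension two. Hence a finitely generated reflexive $S$-module is projective, and it is the intersection of its localizations at the height-one primes of $R$. For the torus, $S=\C[z^{\pm1},w^{\pm1}]$ with $\bar z=z^{-1}$ and $\bar w=w^{-1}$.

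A \emph{lattice} is a finitely generated projective $S$-module $P$ with an $S$-valued hermitian form, linear in the first variable. We write $|v|^2=\ip vv$. The lattice is \emph{positive} if $|v|^2$ is nonzero and non-negative on $X(\R)$ for all $v\ne0$. It is \emph{unimodular} if the form identifies $P$ with its conjugate dual. The standard lattice $S^m$ is denoted by $I_m$, and $\perp$ denotes orthogonal sum. At $\zeta\in X(\C)$ the form pairs the fiber $P(\zeta)$ with the fiber $P(\bar\zeta)$. The rank of this pairing is $\rk_\zeta P$.

\section{Counterexamples}\label{s:examples}

\subsection{Square factors on the torus}

\begin{proposition}\label{p:torusex}
Let $f=5+z+z^{-1}+w+w^{-1}$. The $n\times n$ matrix $\diag(f,1,\dots,1)$ is positive definite on $\T^2$ and has no factorization $B^*B$ with at most $n$ rows.
\end{proposition}

\begin{proof}
The polynomial $zf$ is a monic quadratic in $z$ over $\C[w^{\pm1}]$ with constant term $1$. A root would be a unit $cw^k$, and $cw^k+c^{-1}w^{-k}=-(5+w+w^{-1})$ is impossible. So $f$ is irreducible in $S$, and it cannot equal $\det B\cdot\overline{\det B}$.
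\end{proof}

\subsection{A surface that requires $n+2$ rows}

Let $\Gamma$ be the genus one curve $x^4+y^2=1$, and let $X=\Gamma\times\Gamma$ with coordinates $x_1,y_1,x_2,y_2$. Fix real numbers $s_1,s_2>1$ that are algebraically independent over $\Q$. Put $t_j=(s_j^4-1)^{1/2}$ and $q_j=(s_j,it_j)\in\Gamma(\C)$, and let
\[
h=(s_1-x_1)(s_2-x_2),\qquad
A_0=\begin{pmatrix} h& y_1y_2-t_1t_2\\ y_1y_2-t_1t_2& (s_1^4-x_1^4)(s_2^4-x_2^4)/h\end{pmatrix}\in\Mat_2(R).
\]
Since $s_j^4-x_j^4=y_j^2+t_j^2$, we have $\det A_0=g^2$ with $g=t_2y_1+t_1y_2$. Also $h>0$ on $X(\R)$, so $A_0\succeq0$ there.

\begin{proposition}\label{p:cex}
For $n\ge2$, every factorization $A_0\oplus I_{n-2}=B^*B$ over $S$ has at least $n+2$ rows.
\end{proposition}

The obstruction lies in the Chow group of zero-cycles of the complex affine surface $X_\C$.

\begin{lemma}\label{l:chow}
The class $2[(q_1,q_2)]$ is nonzero in $\CH_0(X_\C)$.
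\end{lemma}

\begin{proof}
Call a point of $X(\C)$ generic if its coordinates $x_1,x_2$ are algebraically independent over $\Q$. The automorphisms of $\C$ permute the generic points transitively and preserve rational equivalence. Each point of $\Gamma(\C)$ is linearly equivalent to a divisor that avoids any given countable set. Applying this in one factor and then in the other shows that the generic points generate $\CH_0(X_\C)$.

If the lemma failed, we would therefore have $2\CH_0(X_\C)=0$. This group is a quotient of $\Pic\Gamma_\C\otimes\Pic\Gamma_\C$, and $\Pic\Gamma_\C$ is divisible, being a quotient of the Jacobian. So $\CH_0(X_\C)=0$. By Mumford's theorem, in the form \cite[Theorem 10.17]{Voi}, a smooth projective surface whose $\CH_0$ is supported on a curve has no nonzero holomorphic $2$-form. But $X_\C$ is the complement of a curve in an abelian surface.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cex}]
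Let $\fn\subset S$ be the ideal of the divisor $D=\{q_1\}\times\Gamma+\Gamma\times\{q_2\}$. Then $\fn\bar\fn=hS$, so $\fn\oplus\bar\fn$ is a unimodular lattice for the form $|(a,b)|^2=(a\bar a+b\bar b)/2h$. Put $\sigma=(y_1-it_1)(y_2-it_2)\in\fn$. The vectors $(h,h)$ and $(\sigma,\bar\sigma)$ have Gram matrix $A_0$. Thus $L=(\fn\oplus\bar\fn)\perp I_{n-2}$ contains a free sublattice $M$ with Gram matrix $A_0\oplus I_{n-2}$.

Suppose there is a factorization with $n+1$ rows. (If there are fewer, add zero rows.) It gives an isometry $M\to I_{n+1}$, which extends to $B\colon L\to E^{n+1}$. We claim that $BL\subseteq S^{n+1}$. It suffices to check this at each height-one prime $\fp$ of $R$.

If $g\notin\fp$, then $M_\fp$ is unimodular, so $L_\fp=M_\fp$ and the claim holds at $\fp$. Next, with $\kappa=t_2/t_1\neq1$,
\[
R/gR=\R[y,x_1,x_2]/(x_1^4-1+y^2,\ x_2^4-1+\kappa^2y^2).
\]
This is a domain, by Eisenstein's criterion at $y=1$ and then at $y=1/\kappa$. It has the nonsingular real point $(0,1,1)$. So $\fp=gR$ is prime, and the discrete valuation ring $R_\fp$ has a formally real residue field. If a sum of squares of elements of $K$ lies in such a ring, then so does each of these elements. Since $|Bv|^2=|v|^2\in R$ for $v\in L$, the claim follows.

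As $L$ is unimodular, $S^{n+1}\cong L\oplus N$ with $N$ of rank one. The total Chern class of $L$ is $(1-D)(1+D)=1-D^2$. From $c(L)c(N)=1$ we get $c_1(N)=0$ and then $D^2=0$. But $D^2=2[(q_1,q_2)]$, which contradicts Lemma~\ref{l:chow}.
\end{proof}

\section{A matricial Positivstellensatz with few squares}\label{s:main}

\begin{theorem}\label{thm:main}
Let $X$ be a nonsingular irreducible affine surface over $\R$ with $X(\R)$ nonempty and compact. If $A=A^*\in\Mat_n(S)$ is positive semidefinite on $X(\R)$, then $A=B^*B$ for some $B\in\Mat_{m\times n}(S)$ with
\[
m=\max\{n+2,\,33\}.
\]
More precisely, $n$ may be replaced in this bound by the rank $r$ of $A$ over $E$.
\end{theorem}

By Proposition~\ref{p:cex}, the bound in terms of $n$ is optimal for each $n\ge31$. The proof has four parts.
\begin{enumerate}
\item The form $A$ is pulled back from a positive unimodular lattice of rank $r+1$.
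\item On the torus every positive unimodular lattice is standard. This gives Theorem~\ref{thm:torus}.
\item On any $X$, unit vectors can be cancelled from $I_m$ when $m\ge34$. Noether normalization reduces this to the scalar case of Theorem~\ref{thm:torus}.
\item A positive lattice of rank at least three that is not too degenerate stably contains a unit vector. Together with (3), this removes rows from a given factorization one at a time.
\end{enumerate}

\begin{remark}
The idea of passing through a unimodular lattice is taken from \cite{DKMV}. Part (1) adds control of its rank, using the construction behind Kneser's neighboring lattices. Part (2) is modeled on the strong approximation arguments of Eichler and Kneser. Parts (3) and (4) follow the pattern of the Bass cancellation and Serre splitting theorems. Those arguments need isotropic vectors when applied to forms, and here the compactness of $X(\R)$ takes their place.
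\end{remark}

\subsection{Rational factorizations and unimodular lattices}

Let $\cO$ be $K$ or a semilocal localization of $R$. Call a unit of $\cO$ \emph{positive} if it is a sum of squares in $K$. By Artin's theorem, this means that it is non-negative on $X(\R)$ wherever it is defined. We use two known results.
\begin{itemize}
\item (Pfister \cite{Pfi}; see \cite[Chapter XI, \S4]{Lam}.) Since $K$ has transcendence degree two over $\R$, each quadratic form $\diag(1,1,d,d)$ with $d\in K^\times$ represents every nonzero sum of squares in $K$.
\item (Panin--Pimenov \cite{PP}.) Over a regular semilocal domain containing $\Q$, a nondegenerate quadratic form that is isotropic over the fraction field has a unimodular isotropic vector.
\end{itemize}

\begin{lemma}\label{l:pfister}
Let $a_1,\dots,a_{k+1}$ and $b_1,\dots,b_k$ be positive units of $\cO$. As hermitian forms over $\C\otimes\cO$, we have $\diag(a_1,\dots,a_{k+1})\cong\diag(b_1,\dots,b_k,d)$ for some positive unit $d$.
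\end{lemma}

\begin{proof}
By induction it suffices to treat $k=1$. The quadratic form $\varphi=\diag(a_1,a_1,a_2,a_2)$ represents $b_1$ over $K$, by Pfister's theorem. Hence $\varphi\perp\diag(-b_1)$ has a unimodular isotropic vector over $\cO$, and it splits off the hyperbolic plane $\diag(b_1,-b_1)$. By Witt cancellation over semilocal rings \cite[Chapter III, \S4]{Bae}, $\varphi$ represents $b_1$ over $\cO$. So $a_1|\alpha|^2+a_2|\beta|^2=b_1$ for some $\alpha,\beta\in\C\otimes\cO$. In the basis $(\alpha,\beta)$, $(-a_2\bar\beta,a_1\bar\alpha)$ the hermitian form is $\diag(b_1,a_1a_2b_1)$.
\end{proof}

\begin{proposition}\label{p:lattice}
Let $A$ and $r$ be as in Theorem~\ref{thm:main}. There are a positive unimodular lattice $L$ of rank $r+1$ and a linear map $T\colon S^n\to L$ with $|Tx|^2=x^*Ax$. If $\det A=|p|^2\ne0$ for some $p\in S$, then $L$ can be taken of rank $n$.
\end{proposition}

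\begin{proof}
Diagonalize $A$ over $E$. Lemma~\ref{l:pfister} gives $A=T^*T$ with $T\in\Mat_{m\times n}(E)$ and $m=r+1$. If $\det A=|p|^2\neq0$, the same lemma shows that $A$ is congruent over $E$ to $\diag(1,\dots,1,d)$. Here $d$ is a norm from $E$, so we can take $m=n$.

For a submodule $N\subseteq E^m$ let $N^\#=\{x\in E^m:\ip xN\subseteq S\}$. The module $M=TS^n$ satisfies $M\subseteq M^\#$. Put
\[
N=M+(S^m+M)^\#=M+(S^m\cap M^\#),\qquad L=N^\#.
\]
Localize at a height-one prime $\fp$ of $R$. Then $S_\fp$ is a principal ideal domain, so finitely generated submodules of full rank equal their double duals. By the modular law,
\[
N_\fp^\#=M_\fp^\#\cap(S_\fp^m+M_\fp)=M_\fp+(M_\fp^\#\cap S_\fp^m)=N_\fp .
\]
The reflexive modules $L$ and $L^\#$ therefore agree at all such $\fp$, and so $L=L^\#\supseteq N\supseteq M$. Thus $L$ is a unimodular lattice. It is positive because it lies in $E^m$.
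\end{proof}

\subsection{Unimodular lattices on the torus}

In this subsection $S=\C[z^{\pm1},w^{\pm1}]$. We use the classical matrix Fej\'er--Riesz theorem (see \cite{Ros}): a univariate matrix Laurent polynomial of degree at most $d$ that is positive definite on $\T$ equals $F^*F$, where $F$ is a square matrix polynomial of degree at most $d$ that is invertible on the closed unit disk.

Let $b\in\C[w]$ be a polynomial whose zeros lie in $0<|w|<1$. Put $\Lambda_b=\C[w^{\pm1},(b\bar b)^{-1}]$, and let $\cV\subseteq\C(w)$ be the ring of functions with no pole at a zero of $b$. Note that $\bar b$ is a unit of $\cV$. Write $e_{jk}(c)$ for the elementary matrix with entry $c$ in position $(j,k)$.

\begin{lemma}\label{l:approx}
For every $c\in\C(w)$ and $N\ge1$ there is $U\in\SU_2(\Lambda_b)$ with $U-e_{12}(c)\in b^N\Mat_2(\cV)$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the set of $c\in\C[w^{\pm1}]/(b^N)=\cV/b^N\cV$ for which $e_{12}(c)$ lifts to $\SU_2(\C[w^{\pm1}])$. It is an additive group. Conjugation by $\diag(\lambda w^k,1)$ with $|\lambda|=1$ shows that it is stable under multiplication by $\lambda w^k$. Every complex number is a sum of numbers of modulus one, so $\mathcal I$ is an ideal.

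Let $q=\varepsilon\bar b^N$ with $\varepsilon>0$ small, and write $1-q\bar q=p\bar p$ by Fej\'er--Riesz. Modulo $b^N$ we have $\bar q\equiv0$ and $p\bar p\equiv1$, and $q$ is a unit. With $J=\diag(1,-1)$ and
\[
U_0=\begin{pmatrix}p&q\\-\bar q&\bar p\end{pmatrix},\qquad\text{we get}\qquad
U_0JU_0^*J\equiv\begin{pmatrix}p&q\\0&\bar p\end{pmatrix}\begin{pmatrix}\bar p&q\\0&p\end{pmatrix}\equiv e_{12}(2pq).
\]
So $\mathcal I$ contains a unit, which proves the lemma for $c\in\cV$.

For general $c$, put $\beta=b/\bar b$, so that $\beta\bar\beta=1$. Choose $k\geq0$ with $\beta^kc\in\cV$, and choose $U_1$ approximating $e_{12}(\beta^kc)$ modulo $b^{N+k}$. Then $U=\diag(\beta^{-k},1)\,U_1\diag(\beta^k,1)$ works.
\end{proof}

\begin{proposition}\label{p:standard}
Every positive unimodular lattice of rank $m$ on the torus is isometric to $I_m$.
\end{proposition}

\begin{proof}
Projective $S$-modules are free \cite{Swa}. So the lattice has a Gram matrix $H\in\GL_m(S)$, which is positive definite on $\T^2$. Its determinant is a positive constant, and we scale it to $1$. We must find $G\in\SL_m(S)$ with $H=G^*G$.

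We first allow denominators in $w$. Let $\Lambda$ be the ring of rational functions of $w$ without poles on $\T$. Write $H=\sum_{|j|\le d}H_j(w)z^j$. For fixed $w\in\T$, take the Fej\'er--Riesz factorization $H(\cdot,w)=F^*F$. Since $\det F\cdot\overline{\det F}=1$ and $\det F(0)\ne0$, the polynomial $\det F$ is constant. Hence
\[
Q=F^{-1}F(0)=I+\sum_{k=1}^{md}Q_kz^k
\]
is a polynomial of determinant $1$. Moreover $Q^*HQ=F(0)^*F(0)$ does not depend on $z$, and $HQ=F^*F(0)$ contains no positive powers of $z$. The last fact gives
\[
\sum_{k=1}^{md}H_{j-k}(w)Q_k=-H_j(w)\qquad(1\le j\le md).
\]
The block Toeplitz matrix of this system is positive definite for every $w\in\T$. By Cramer's rule the $Q_k$, as functions of $w$, have entries in $\Lambda$. So $Q\in\SL_m(\Lambda[z])$, and $Q^*HQ\in\Mat_m(\Lambda)$ is positive definite on $\T$. Clearing denominators and applying Fej\'er--Riesz in $w$ gives $Q^*HQ=C^*C$ with $C\in\GL_m(\Lambda)$. Then $G_1=CQ^{-1}$ satisfies $H=G_1^*G_1$. After multiplying its first row by $\overline{\det G_1}$, we may assume $\det G_1=1$.

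Now we remove the denominators. Choose $b$ as above with $G_1\in\SL_m(\Lambda_b[z^{\pm1}])$. The ring $\C(w)[z^{\pm1}]$ is euclidean, so $G_1^{-1}$ is a product of matrices $e_{jk}(cz^s)$ with $c\in\C(w)$ and $s\in\Z$. Each factor is conjugate to $e_{jk}(c)$ by a diagonal unitary matrix with entries $1$ and $z^s$. By Lemma~\ref{l:approx}, each factor can be approximated modulo $b^N\Mat_m(\cV[z^{\pm1}])$ by an element of $\SU_m(\Lambda_b[z^{\pm1}])$. Let $U$ be the product of these approximations. For large $N$,
\[
G:=UG_1\in I+b\,\Mat_m(\cV[z^{\pm1}]).
\]
We still have $H=G^*G$ and $\det G=1$. Neither $G$ nor $G^*=HG^{-1}$ has a pole at a zero of $b$. So $G$ has no pole at a zero of $b$ or of $\bar b$, and $G\in\SL_m(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Propositions~\ref{p:lattice} and~\ref{p:standard} give a Laurent polynomial factor $B$ with $r+1\le n+1$ rows, and one with $n$ rows if $\det A=|p|^2\neq0$. Multiplying $B$ by a power of $zw$ makes it analytic. Conversely, a square factor gives $\det A=|\det B|^2$.
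\end{proof}

\subsection{Cancellation of unit vectors}

We return to a general $X$. By Noether normalization, $R$ is finite over a polynomial ring $R_0=\R[x_1,x_2]$. Scale the $x_j$ so that $|x_j|\le1$ on $X(\R)$.

\begin{lemma}\label{l:plane}
Let $P$ be a positive lattice with $\rk_\zeta P\ge9$ for all $\zeta$, and let $\mathcal F$ be a finite set of maximal ideals of $R_0$. There is a nonzero $\delta\in R_0$, lying in no ideal of $\mathcal F$, with the following property. For every $a\in R_0$ that is non-negative on $[-2,2]^2$, there is $q\in P$ with $|q|^2=\delta^2a$.
\end{lemma}

\begin{proof}
We may assume $\mathcal F\ne\emptyset$. Invert in $R$ all elements of $R_0$ that lie in no ideal of $\mathcal F$. This gives a semilocal ring $\cO$. Choose $\rho\in(1,2)$ such that $\epsilon_j=\rho^2-x_j^2$ is a unit of $\cO$ for $j=1,2$. For $\alpha\subseteq\{1,2\}$ put $\epsilon_\alpha=\prod_{j\in\alpha}\epsilon_j$. These are positive units.

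By the Chinese remainder theorem, $P\otimes\cO$ contains a vector $v$ with $|v|^2\in\cO^\times$. Splitting it off lowers the rank of the form by one at each closed point. Repeating this gives nine orthogonal vectors whose norms are positive units. Apply Lemma~\ref{l:pfister} and clear denominators. We obtain $\delta\in R_0\cap\cO^\times$ and eight orthogonal vectors $q_{\alpha,l}\in P$, with $l=1,2$, such that $|q_{\alpha,l}|^2=\delta^2\epsilon_\alpha$.

Substitute $x_j=\rho\cos\theta_j$ in $a$. By Theorem~\ref{thm:torus} the result is $|p_1|^2+|p_2|^2$ for trigonometric polynomials $p_l$. Write
\[
p_l=\sum_\alpha p_{\alpha,l}(x_1,x_2)\prod_{j\in\alpha}\rho\sin\theta_j,\qquad p_{\alpha,l}\in\C[x_1,x_2].
\]
Averaging over the sign changes $\theta_j\mapsto\pm\theta_j$ gives $a=\sum_{\alpha,l}\epsilon_\alpha|p_{\alpha,l}|^2$. Take $q=\sum_{\alpha,l} p_{\alpha,l}q_{\alpha,l}$.
\end{proof}

\begin{proposition}\label{p:cancel}
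If $m\ge34$ and $u\in I_m$ satisfies $|u|^2=1$, then $u^\perp\cong I_{m-1}$.
\end{proposition}

\begin{proof}
Divide the first $33$ coordinates into three blocks of size $11$. The vector $u(\zeta)$ is never zero. For fixed $\zeta$, the vanishing of one block of $gu(\zeta)$ therefore imposes $11$ independent linear conditions on $g\in\GL_m(\C)$. Since $\dim X=2$ and the unitary group is Zariski dense in $\GL_m(\C)$, we may assume after a constant unitary change of basis that no block of $u$ vanishes anywhere on $X(\C)$. The vectors supported in the $l$th block and orthogonal to $u$ then form a direct summand $P_l$ of rank $10$ in that block. It satisfies $\rk_\zeta P_l\ge9$ for all $\zeta$.

Apply Lemma~\ref{l:plane} to $P_1,P_2,P_3$ in turn. Choose $\delta_1\ne0$. Choose $\delta_2$ vanishing on no component of $\{\delta_1=0\}$, and then $\delta_3$ vanishing at no point of the finite set $\{\delta_1=\delta_2=0\}\subset\C^2$. Then $1=\sum b_l\delta_l^2$ with $b_l\in R_0$, and $\sigma=\sum\delta_l^2$ is positive on $\R^2$. Let $g\in R_0$ be a close uniform approximation to $1/\sigma$ on $[-2,2]^2$. The polynomials $a_l=g+(1-g\sigma)b_l$ are positive on this square, and $\sum a_l\delta_l^2=1$.

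Choose $q_l\in P_l$ with $|q_l|^2=a_l\delta_l^2$. Then $q=q_1+q_2+q_3$ is a unit vector orthogonal to both $u$ and the last basis vector $e_m$. The vectors $u-q$ and $q-e_m$ have norm $2$, so the reflections in them are isometries of $I_m$. They carry $u$ to $q$ and $q$ to $e_m$.
\end{proof}

\subsection{Stable splitting of a unit vector}

In this subsection $P$ is a positive lattice with
\begin{equation}\label{eq:hyp}
\rank P\ge3,\qquad \rk_\zeta P\ge2\quad\text{for all }\zeta\in X(\C).
\end{equation}
We first construct a unit vector $v/c$ with a well-behaved denominator.

\begin{lemma}\label{l:isotropic}
There are $v\in P$ and $c\in S$ such that $|v|^2=|c|^2$, $\re c>0$ on $X(\R)$, and $\ip vP+cS=S$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the set where $\rk_\zeta P<\rank P$. It is empty or a curve, and it is stable under conjugation. A \emph{generic} element of a module will mean one outside a nowhere dense semialgebraic subset of a sufficiently large finite-dimensional generating subspace.

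\emph{Step 1: a rational unit vector.}
By \eqref{eq:hyp}, the Gram determinant of a generic pair $q_1,q_2\in P$ is nonzero and vanishes on no component of $\Delta$. Lemma~\ref{l:pfister} gives $u\in Eq_1+Eq_2$ with $|u|^2=1$. Put
\[
\fa=\{a\in S: au\in P\},\qquad \fc=\fa+\fa\ip uP .
\]
The ideal $\fa$ is reflexive, hence invertible.

The set $V(\fc)$ is finite. Indeed, let $\mathfrak P$ be a height-one prime of $S$ and let $a$ generate $\fa$ at $\mathfrak P$. Then $au\notin\mathfrak PP_{\mathfrak P}$. Either $P$ or the pair $q_1,q_2$ has Gram determinant invertible at $\mathfrak P$, so $\ip{au}P\not\subseteq\mathfrak P$.

Let $Z=V(\fc)\cup V(\bar\fc)$, and let $\fr\subseteq R$ be the vanishing ideal of $Z$. Every real point of $V(\fa)$ lies in $Z$, by the identity $|au|^2=|a|^2$ and the Cauchy--Schwarz inequality.

For $p\in P$ put $\gamma=1-\ip up$. Then $\fb=\gamma\fa$ is an ideal of $S$. Put $C=V(\fb)$ and $\bar C=V(\bar\fb)$. In Steps 2--5 we find $p$ such that
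\begin{enumerate}
\item[(i)] $|p|^2<1$ on $X(\R)\setminus Z$;
\item[(ii)] $1-|p|^2\in\fr(\fb+\bar\fb)$;
\item[(iii)] $\ip{p-u}P$ vanishes at no point outside $Z\cup V(\fa)$.
\end{enumerate}

\emph{Step 2: condition (ii) along $Z$.}
If $Z=\emptyset$, put $\fs=R$ and $p_0=0$. Otherwise choose a generic $q\in P$. Then $q\notin Eu$, the function $|q|^2$ has no zero on $Z$, and $\fa+\fa\ip uq$ has finitely many zeros. Let $\hat R$ and $\hat S$ be the $\fr$-adic completions. They are finite products of regular local rings of dimension two. By Hensel's lemma, $|q|^2=\rho^2$ for a unit $\rho\in\hat R$. Let $a_1\in\fa$ generate $\fa\hat S$, and put $a_2=a_1\ip uq/\rho\in\hat S$.

For $\omega\in\T$, the vector $\hat p=\bar\omega q/\rho$ has $|\hat p|^2=1$, and its ideal $\fb$ is generated by $\beta=a_1-\omega a_2$. A height-one prime of $\hat S$ that contains $\beta$ and $\bar\beta$ also contains
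\[
a_1\bar a_1-a_2\bar a_2=|a_1q-\ip qu a_1u|^2/|q|^2 .
\]
This is a non-zerodivisor that does not depend on $\omega$, so only finitely many primes can occur. None of them contains both $a_1$ and $a_2$, so each contains $\beta$ for at most one $\omega$. Fix any other $\omega$. Then $(\beta,\bar\beta)\supseteq\fr^N\hat S$ for some $N$.

Put $\fs=\fr^{N+1}$, and choose $p_0\in P$ congruent to $\hat p$ modulo $\fs^2$. Every $p\in p_0+\fs^2P$ has $1-|p|^2\in\fs^2$. By Nakayama's lemma, it also has $(\fb+\bar\fb)\hat S\supseteq\fr^N\hat S$. So (ii) holds locally at $Z$ for all such $p$.

\emph{Step 3: condition (i) and general position.}
Let $h$ be the sum of the squares of a set of generators of $\fs$, scaled so that $h\le1$ on $X(\R)$. On $X(\R)$, the function $h$ is positive off $Z$, and each element of $\fs^2$ is bounded by a constant multiple of $h$. Call $p\in p_0+\fs^2P$ \emph{admissible} if $|p|\le1-\varepsilon h$ on $X(\R)$ for some $\varepsilon>0$. This implies (i).

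Admissible vectors exist. For large $k$ we have $|p_0|^2\le(1+h)^k$ on $X(\R)$, and then $p=(1-h)^kp_0$ has $|p|^2\le1-h$. Admissibility is preserved when we add $sp_1$, where $p_1\in\fs^2P$ is fixed and $s\in S$ is small enough on $X(\R)$. For admissible $p$, the set $C$ has no real point outside $Z$, because $|\ip up|\le|p|<1$ there.

Let $\zeta\notin Z$ be nonreal. Since $\zeta\notin V(\fc)$, the condition $\zeta\in C$ is either impossible or an affine condition of real codimension two on $p(\bar\zeta)$. The values $p(\zeta)$ and $p(\bar\zeta)$ vary independently, so $\zeta\in C\cap\bar C$ has real codimension at least four. The real dimensions of $X(\C)$ and $\Delta$ are $4$ and at most $2$. After a small generic perturbation in $\fs^2P$ we may therefore assume that
\[
C\cap\Delta\text{ is finite},\qquad Y:=(C\cap\bar C)\setminus Z\text{ is finite},\qquad Y\cap\Delta=\emptyset .
\]

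From now on we change $p$ only by elements of $W=\{x\in P:\ip xu=0\}$. This leaves $\gamma$, $\fb$, $C$ and $Y$ unchanged. Since $\fc=\fb+\fa\ip uP$, the map $\ip\cdot u\colon P\to\bar\fa^{-1}$ is surjective near each point of $\bar C\setminus Z$. Near such a point, $W$ is a direct summand of $P$ of corank one.

\emph{Step 4: conditions (ii) and (iii) along $Y$.}
Let $\fj\subseteq R$ be the $k$th power of the vanishing ideal of $Y$, with $k$ so large that $\fj\subseteq\fb+\bar\fb$ locally at $Y$. Fix a conjugate pair $\zeta,\bar\zeta\in Y$. The module $F=P/\fm_\zeta^kP$ is free of rank at least three over $S/\fm_\zeta^k$. Since $\zeta\notin\Delta$, the form identifies $P/\fm_{\bar\zeta}^kP$ with the dual $F^*$. So each vector of $P$ gives a pair in $F\times F^*$.

Let $a$ generate $\fa$ at $\zeta$ and $\bar\zeta$. Let $(y,\eta)$ be the pair given by $au$, and $(x,\xi)$ the pair given by $p$. By the last paragraph of Step 3, $y$ and $\eta$ are nonzero modulo $\fm_\zeta$. Changing $p$ by $W$ changes $(x,\xi)$ arbitrarily, subject to keeping $\eta(x)$ and $\xi(y)$ fixed. Also $|p|^2\equiv\xi(x)$.

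Modulo $\fm_\zeta$, the possible $x$ fill an affine space of dimension at least two. Choose $x$ linearly independent of $y$ modulo $\fm_\zeta$. The possible $\xi$ with $\xi(x)=1$ then fill an affine space of dimension at least one. Choose one with $\bar a\xi\not\equiv\eta$ modulo $\fm_\zeta$. Now $|p|^2\equiv1$ to order $k$ at $\zeta$ and $\bar\zeta$. At each of these two points that lies outside $V(\fa)$, the value of $p-u$ is nonzero, so (iii) holds there.

By the Chinese remainder theorem, one vector $p_1\in\fs^2W$ makes the required change at all points of $Y$. The ideal $\fj$ has no real zeros, so by the Stone--Weierstrass theorem $1+\fj$ contains elements $s$ that are arbitrarily small on $X(\R)$. Replace $p$ by $p+sp_1$. The new $p$ is admissible. It satisfies (ii), because $\fr(\fb+\bar\fb)$ has no zeros outside $Y\cup Z$.

\emph{Step 5: condition (iii).}
For $a\in\fa$ we have $\ip{p-u}{au}=-\overline{a\gamma}$. So (iii) can fail only on the curve $\bar C$. Let $\zeta\in\bar C\setminus(Y\cup Z\cup V(\fa))$. The module $\fj\fs^2W$ maps onto a hyperplane of $P(\zeta)$. Failure of (iii) at $\zeta$ for $p+p_1$ therefore imposes at least $\rk_\zeta P-1$ independent complex affine conditions on $p_1\in\fj\fs^2W$. This number is at least two outside the finite set $\bar C\cap\Delta$, and at least one on that set. So a small generic $p_1$ achieves (iii) and preserves (i) and (ii).

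\emph{Step 6: the vector $v$.}
Averaging the relation (ii) with its conjugate gives $a\in\fr\fa$ with
\begin{equation}\label{eq:a}
a\gamma+\overline{a\gamma}=1-|p|^2 .
\end{equation}
We claim that some solution has $\re a<1$ on $X(\R)$. At a real point of $Z$, every solution vanishes. At a real point $\zeta\notin Z$, pick $a_0\in\fr\fa$ with $a_0(\zeta)\ne0$. Adding a real multiple of $ia_0\overline{a_0\gamma}$ gives a solution for which $a\gamma$ is real at $\zeta$. At this point,
\[
|a|=\frac{1-|p|^2}{2|\gamma|}\le\frac{1-|p|^2}{2(1-|p|)}<1 .
\]
By compactness there are solutions $a^{(1)},\dots,a^{(l)}$ such that the sets $\{\re a^{(j)}<1\}$ cover $X(\R)$. Approximate a subordinate partition of unity by elements $g_j\in R$ with $\sum g_j=1$. Then $a=\sum g_ja^{(j)}$ proves the claim.

Put $v=p-au$ and $c=1-a$. Then $\re c>0$ on $X(\R)$, and \eqref{eq:a} says that $|v|^2=|c|^2$. If $c(\zeta)=0$, then $a(\zeta)=1$. In that case $\zeta\notin Z\cup V(\fa)$, and $v$ agrees with $p-u$ at $\zeta$. By (iii), $\ip vP$ does not vanish at $\zeta$. Hence $\ip vP+cS=S$.
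\end{proof}

\begin{proposition}\label{p:split}
If $P$ satisfies \eqref{eq:hyp}, then $P\perp I_k$ contains $k+1$ orthonormal vectors for some $k$.
\end{proposition}

\begin{proof}
Take $v$ and $c$ from Lemma~\ref{l:isotropic}. In $P'=P\perp Se_1$, where $|e_1|^2=1$, put $v'=v+ce_1$ and $c'=\sqrt2\,c$. Then $|v'|^2=|c'|^2$, and there is $q\in P'$ with $\ip{v'}q=1$. Since $\re c'>0$, a large real constant $\lambda>1$ satisfies $|\lambda-1/c'|^2<\lambda^2-1$ on $X(\R)$. For $g\in R$ put
\[
x=(\lambda\bar c'-1)\bigl(gv'+(1-g|c'|^2)q\bigr),\qquad\text{so that}\qquad \ip{v'}x=\lambda c'-1 .
\]
Choose $g$ close to $|c'|^{-2}$ on $X(\R)$. Then $|x|^2$ is close to $|\lambda-1/c'|^2$, and so $\lambda^2-1-|x|^2>0$ on $X(\R)$. By Schm\"udgen's theorem \cite{Smu}, a function in $R$ that is strictly positive on the compact set $X(\R)$ is a sum of squares. Thus $\lambda^2-1-|x|^2=|\xi|^2$ for some $\xi$ in the span of further orthonormal vectors $e_2,\dots,e_k$.

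Now work in the indefinite lattice $P\perp I_k\perp St$, where $|t|^2=-1$. Put
\[
y=v'+c't,\qquad t'=x+\xi+\lambda t .
\]
Then $|y|^2=0$, $|t'|^2=-1$, $\ip y{t'}=-1$ and $\ip{t'}t=-\lambda$. The vector $t-t'$ has the nonzero constant norm $2\lambda-2$, and the reflection in it exchanges $t$ and $t'$. Hence $t'^\perp\cong t^\perp=P\perp I_k$.

The vectors $f_1=\sqrt2\,e_1+t$ and $f_j=e_j$ for $2\le j\le k$ are orthonormal and orthogonal to $y$. It follows that the $k+1$ vectors
\[
y-t',\qquad f_j+\ip{f_j}{t'}y\quad(1\le j\le k)
\]
are orthonormal and lie in $t'^\perp$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}

Take $T\colon S^n\to L$ from Proposition~\ref{p:lattice}, and put $M=TS^n$, which has rank $r$. The Gram matrix of a set of generators of $L$ is positive semidefinite on $X(\R)$. By \cite[Theorem 3.1]{DKMV}, recalled in the introduction, it is a hermitian square. The factor defines an isometric embedding $L\subseteq I_N$ for some $N$; it is well defined because $I_N$ is positive.

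The lattice $L^\perp\subseteq I_N$ is unimodular. The orthogonal complement $L_1$ of $M$ in $L$ is reflexive of rank one. So $P=L_1\perp L^\perp\subseteq I_N$ is a lattice with
\begin{equation}\label{eq:ind}
\ip PM=0,\qquad \rank P=N-r,\qquad \rk_\zeta P\ge\rank P-1\quad\text{for all }\zeta .
\end{equation}

Suppose $N>\max\{r+2,33\}$. Then $P$ satisfies \eqref{eq:hyp}. By Proposition~\ref{p:split},
\[
P\perp I_k=P_1\perp U\subseteq I_{N+k}\qquad\text{with }U\cong I_{k+1}.
\]
Since $N\ge34$, we can apply Proposition~\ref{p:cancel} $k+1$ times. It shows that the orthogonal complement of $U$ in $I_{N+k}$ is isometric to $I_{N-1}$. This complement contains $M$ and $P_1$, and \eqref{eq:ind} holds with $P_1$ and $N-1$ in place of $P$ and $N$.

By descending induction, $M$ embeds isometrically in $I_m$ with $m=\max\{r+2,33\}$. The matrix $B$ of the composite map $S^n\to M\to I_m$ satisfies $B^*B=A$. \qed

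\section{Corollaries}\label{s:cors}

The Pythagoras number of a ring is the least $k$ such that every sum of squares in the ring is a sum of $k$ squares.

\begin{corollary}\label{c:pyth}
Every $f\in\R[X]$ that is non-negative on $X(\R)$ is a sum of $66$ squares in $\R[X]$. The Pythagoras number of $\R[S^1\times S^1]$ is $4$.
\end{corollary}

\begin{proof}
A hermitian square in $S$ is a sum of two squares in $R$. So the upper bounds follow from Theorems~\ref{thm:main} and~\ref{thm:torus} with $n=1$. The function field of the torus is $\R(s,t)$, in which the Motzkin polynomial is not a sum of three squares \cite{CEP}. Multiplying it by a suitable square gives a non-negative element of $\R[S^1\times S^1]$ that needs four squares.
\end{proof}

The second assertion of the next corollary is the two-dimensional analog of the existence of compactly supported orthonormal Wannier functions for translation invariant, strictly local projections in one dimension; see \cite{SR}.

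\begin{corollary}\label{c:para}
Let $S=\C[z^{\pm1},w^{\pm1}]$. Every $B\in\Mat_{m\times n}(S)$ with $B^*B=I$ can be completed to a unitary matrix in $\Mat_m(S)$. Every hermitian idempotent in $\Mat_m(S)$ has the form $BB^*$ with $B$ a matrix over $S$ and $B^*B=I$.
\end{corollary}

\begin{proof}
The kernel of $B^*$ and the range of a hermitian idempotent are positive unimodular lattices. By Proposition~\ref{p:standard} they have orthonormal bases.
\end{proof}

Finally, let $\mathcal A_{2,2}=\C[(\Z_2*\Z_2)\times(\Z_2*\Z_2)]$. By \cite[Corollary 4.2]{DKMV}, an element that is positive semidefinite in all $*$-representations is a sum of hermitian squares.

\begin{corollary}\label{c:bell}
Every positive semidefinite $a\in\mathcal A_{2,2}$ is a sum of five hermitian squares.
\end{corollary}

\begin{proof}
As in \cite{DKMV}, write the group as $\Z^2\rtimes G$ with $G=\Z_2\times\Z_2$. Let $\pi\colon\mathcal A_{2,2}\to\C[\Z^2]$ be the projection that discards the group elements outside $\Z^2$. Consider the $4\times4$ matrix $A=(\pi(g^{-1}ah))_{g,h\in G}$. Its value at a point of $\T^2$ is the image of $a$ in the representation induced from the corresponding character of $\Z^2$, so $A\succeq0$ on $\T^2$. By Theorem~\ref{thm:torus}, $A=B^*B$ with $B$ of size $5\times4$. Put $b_j=\frac12\sum_gB_{j,g}\,g^{-1}$. Since $\sum_gg\,\pi(g^{-1}x)=x$ for all $x$,
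\[
\sum_{j=1}^5b_j^*b_j=\frac14\sum_{g,h}g\,\pi(g^{-1}ah)\,h^{-1}=a.\qedhere
\]
\end{proof}

\end{document}
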